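\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,url,mathptmx}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\fa}{\mathfrak a}
\newcommand{\av}{\alpha^{\vee}}
\newcommand{\im}{\sqrt{-1}\,}

\begin{document}
\title[Palais--Smale condition for Toda systems]{The Palais--Smale condition for singular Toda systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the energy functional of the Toda system on a closed surface satisfies the Palais--Smale condition whenever no parameter lies in an explicit discrete set determined by the Weyl group. The Lie algebra is any simple Lie algebra, the singular sources are arbitrary, and the potentials are only continuous. None of the excluded values can be dropped. In particular, for the mean field equation with smooth potential, the Palais--Smale condition holds if and only if the parameter is not critical. The proof uses a holonomy estimate in place of the Pohozaev identity.
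\end{abstract}

\maketitle

\section{Introduction}

Elliptic systems with exponential nonlinearity on surfaces describe conical metrics, holomorphic curves, mean field limits of point vortices and self-dual Chern--Simons condensates. Let $(M,g)$ be a closed connected surface of area $1$. Let $(a_{ij})$ be the Cartan matrix of a complex simple Lie algebra $\mathfrak g$ of rank $n$, and put $I=\{1,\dots,n\}$. We study the Toda system
\begin{equation}\label{toda}
\Delta_g u_i+\sum_{j\in I}a_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\Big)=4\pi\sum_{p\in S}\gamma_{p,i}(\delta_p-1),\qquad i\in I .
\end{equation}
Here $\rho_i>0$, the $h_i$ are positive continuous functions, $S\subset M$ is finite and $\gamma_{p,i}>-1$. We set $\gamma_{p,i}=0$ for $p\notin S$. When $n=1$, \eqref{toda} is the mean field equation with parameter $2\rho_1$.

Compactness of exact solutions has been studied in depth. For $n=1$ it goes back to Brezis--Merle \cite{bm}, Li--Shafrir \cite{ls}, Li \cite{li} and Bartolucci--Tarantello \cite{bt}. For $SU(3)$, Jost--Lin--Wang \cite{jlw} found the local masses at a regular point, and Lin--Wei--Zhang \cite{lwz} proved that they form a finite set at a singular source. Lin--Wei--Yang--Zhang \cite{lwyz} and Lin--Yang--Zhong \cite{lyz} determined them up to integers for the types $A_n,B_n,C_n,G_2$. Nie \cite{nie1} treated all simple Lie algebras when the coefficients are constant. The degree of the $SU(3)$ system has recently been computed by Lee--Li--Wei--Yang--Zhang \cite{deg1,deg2}.

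System \eqref{toda} is variational, and the compactness that variational methods ask for is that of \emph{approximate} solutions. Whether the Palais--Smale condition holds is a long-standing question, already for $n=1$ and $S=\emptyset$. The supercritical existence theory was built so as to avoid it. One solves the problem for almost every parameter by Struwe's monotonicity trick, or uses the deformation lemma of Lucia \cite{lucia}, and then appeals to the compactness of exact solutions; see \cite{st,djlw,djadli,mal,bjmr}. Palais--Smale sequences for $n=1$ were studied by Ohtsuka--Suzuki \cite{os}. The closest result known to us is that of Malizia \cite{malizia}, who proved their compactness for $n=1$ under an additional bound on the Morse index. In this article we answer the question for all the systems \eqref{toda}.

To state the results, let $\alpha_i$, $\av_i$ and $\omega_i$ be the simple roots, simple coroots and fundamental weights. Thus $a_{ij}=\alpha_i(\av_j)$ and $\omega_i(\av_j)=\delta_{ij}$. Let $\fa$ be the real span and $Q$ the integer span of the $\av_i$, and let $W$ be the Weyl group. Fix a $W$-invariant inner product on $\fa$. Then
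$$\langle \av_i,\xi\rangle=d_i\,\alpha_i(\xi)\quad\mbox{for }\xi\in\fa,\qquad d_i=\tfrac12|\av_i|^2 .$$
We identify $(u_1,\dots,u_n)$ with the $\fa$-valued function $u$ for which $\alpha_i(u)=u_i$, and work in
$$X=\Big\{u\in H^1(M,\fa):\ \int_Mu=0\Big\},\qquad \|u\|^2=\int_M|\nabla u|^2 .$$
Let $G$ be the Green's function of $-\Delta_g$ with zero mean, and put
\begin{gather*}
\tilde h_i=h_i\exp\Big(-4\pi\sum_{p\in S}\gamma_{p,i}G(\cdot,p)\Big),\\
L_i(u)=\log\int_M\tilde h_ie^{u_i},\qquad f_i(u)=\rho_i\tilde h_ie^{u_i-L_i(u)} .
\end{gather*}
The regular parts of the solutions of \eqref{toda} are, up to additive constants, the critical points of
$$J(u)=\frac12\|u\|^2-\sum_{i\in I}d_i\rho_iL_i(u),\qquad J'(u)=-\Delta_gu-\sum_{i\in I}\big(f_i(u)-\rho_i\big)\av_i .$$
We call these critical points solutions as well. The \emph{Palais--Smale condition} asks that every sequence with $J(u^k)$ bounded and $J'(u^k)\to0$ in $X^*$ have a subsequence converging in $X$. We shall also use the norm
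$$\|\mathcal E\|_*=\inf\big\{\|\phi\|+\|\zeta\|_{L^1}:\ \mathcal E=-\Delta_g\phi+\zeta,\ \ \phi\in X,\ \zeta\in L^1(M,\fa)\big\},$$
which is at most the norm of $X^*$.

\begin{Def}\label{def1}
For $p\in M$ define $\mu_p\in\fa$ by $\alpha_i(\mu_p)=1+\gamma_{p,i}$. The set of critical values of the $i$-th parameter is
$$\Gamma_i=\Big\{4\pi\Big(N+\sum_{p\in S}\omega_i(\mu_p-w_p\mu_p)\Big):\ N\in\mathbb N\cup\{0\},\ w_p\in W\Big\}.$$
\end{Def}

\begin{thm}\label{main}
Suppose $\rho_i\notin\Gamma_i$ for all $i\in I$. Then there are $\epsilon,R>0$ such that every $u\in X$ with $\|u\|\ge R$ satisfies
\begin{equation}\label{alt}
J(u)\ge\epsilon\|u\|^2\qquad\mbox{or}\qquad\|J'(u)\|_*\ge\epsilon .
\end{equation}
Consequently every sequence with $\sup_kJ(u^k)<\infty$ and $J'(u^k)\to0$ in $X^*$ has a subsequence that converges in $X$ to a solution. In particular $J$ satisfies the Palais--Smale condition.
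\end{thm}

\begin{rem}
If $S=\emptyset$, the hypothesis is $\rho_i\notin4\pi\mathbb N$. If $n=1$, it says that $2\rho_1$ is not of the form $8\pi N+8\pi\sum_{p\in S'}(1+\gamma_{p,1})$ with $N\ge0$ an integer and $S'\subset S$. This is the classical condition of \cite{bt}. For $SU(3)$, the six vectors $2(\mu_p-w\mu_p)$, written in the basis $\av_1,\av_2$, are the six points from which the finite set of \cite{lwz} is generated.
\end{rem}

Without sources no information on the energy is needed.

\begin{thm}\label{reg}
Suppose $S=\emptyset$ and $\rho_i\notin4\pi\mathbb N$ for all $i\in I$. Then every sequence with $J'(u^k)\to0$ in $X^*$ has a subsequence that converges in $X$.
\end{thm}

The next theorem shows that the sets $\Gamma_i$ are optimal, and that in the presence of sources the first alternative in \eqref{alt} cannot be removed.

\begin{thm}\label{sharp}
Let the $h_i$ be smooth.
\begin{enumerate}
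\item For each $i\in I$ and each positive $t\in\Gamma_i$, there is a parameter $\rho$ with $\rho_i=t$ at which the Palais--Smale condition fails. Hence for $n=1$ the condition holds if and only if $\rho_1\notin\Gamma_1$.
\item Let $n=1$, $S=\{p\}$ and $\gamma=\gamma_{p,1}>1$. For every $\rho_1$ in the noncritical interval $(4\pi,4\pi\min\{2,\gamma\})$ there is an unbounded sequence with $J'(u^k)\to0$ in $X^*$.
\end{enumerate}
\end{thm}

For $n\ge2$ we do not claim that the condition fails at every point of the hyperplane $\rho_i=t$.

Theorem \ref{main} makes standard critical point theory available for $J$. We record two consequences.

\begin{cor}\label{morse}
Suppose $\rho_i\notin\Gamma_i$ for all $i$. For sufficiently negative $a$, the homotopy type of $\{J\le a\}$ depends neither on $a$ nor on the positive continuous functions $h_i$. If this set is not contractible, then \eqref{toda} has a solution.
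\end{cor}

For example, the low sublevels are shown in \cite{bjmr} to be noncontractible for $SU(3)$ on orientable surfaces of positive genus, when $\gamma_{p,i}\ge0$ and the $h_i$ are smooth. That existence theorem therefore holds for continuous $h_i$ and all $\rho$ with $\rho_i\notin\Gamma_i$.

The $L^1$ errors allowed in \eqref{alt} are the ones produced by parabolic flows of the kind studied in \cite{cas,lsw}.

\begin{cor}\label{flow}
Let $S=\emptyset$, let the $h_i$ be smooth and let $\rho_i\notin4\pi\mathbb N$ for all $i$. Let $u$ be a smooth solution on $M\times[0,\infty)$ of
$$\sum_{i\in I}\partial_t(e^{u_i})\,\av_i=\Delta_gu+\sum_{i\in I}\big(f_i(u)-\rho_i\big)\av_i ,$$
and put $\hat u(t)=u(t)-\int_Mu(t)$. Then either $J(\hat u(t))\to-\infty$, or $\hat u(t_k)$ converges weakly in $X$ to a solution of \eqref{toda} for some $t_k\to\infty$.
\end{cor}

We now explain the strategy. A Palais--Smale sequence solves a Toda system whose coefficients are multiplied by $e^{\phi_i^k}$, where $\phi^k\to0$ only in $H^1$. The analysis of \cite{lwz} rests on Pohozaev identities for groups of bubbles. For our sequences these identities are false in general: the local mass in Theorem \ref{sharp}(2) violates them. We use instead the zero curvature form of the Toda system \cite{lez}. Its holonomy was brought into blowup analysis in \cite{jlw}, and monodromy arguments are central in \cite{lwyz,lyz}. Our first observation is that, for a suitable connection, the error contributes to the curvature only through the products $|\nabla\phi^k|\sqrt{f_i(u^k)}$. These are small in $L^1$ by the Cauchy--Schwarz inequality. Since the structure group is compact, this controls the holonomy, and the local mass at $p$ equals $\mu_p-w\mu_p$ modulo $Q$. No selection of bubbles is needed.

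This determines the critical values only up to integers of unknown sign. To find the sign we follow the circular averages of $u^k$ around a source on a logarithmic scale. In the limit they trace a path in a Weyl chamber. The element $w$ can change only where the path touches a wall, and only by reflections in the walls touched. This gives a lower bound for the Dirichlet integral in terms of $w$, in the spirit of the improved Moser--Trudinger inequalities of \cite{mr}. Comparison with the upper bound on $J$ finishes the proof.

Section two contains basic facts on almost critical sequences. In section three we prove the holonomy estimate, and in section four the lower bound for the energy. Theorems \ref{main} and \ref{reg} and the corollaries are proved in section five, and Theorem \ref{sharp} in section six.

\section{Almost critical sequences}

We use two classical facts. The first is the Moser--Trudinger inequality. It implies that if $u^k\rightharpoonup u$ in $X$, then $e^{u^k_i}\to e^{u_i}$ in every $L^q$, $q<\infty$. Since $\tilde h_i\in L^q$ for some $q>1$, the functional $J$ is $C^1$ and
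\begin{equation}\label{cc}
u^k\rightharpoonup u\ \mbox{ in }X\quad\Longrightarrow\quad f_i(u^k)\to f_i(u)\ \mbox{ in $L^q$ for some $q>1$}.
\end{equation}
Recall that $L^q$ embeds in $H^{-1}$ for $q>1$. The second fact is the inequality of Brezis--Merle \cite[Theorem 1]{bm}: if $\Omega\subset\mathbb R^2$ is a disk, $\psi=0$ on $\partial\Omega$ and $0\ne\Delta\psi\in L^1(\Omega)$, then
\begin{equation}\label{bmi}
\int_\Omega\exp\big(2\pi|\psi|/\|\Delta\psi\|_{L^1}\big)\le C(\Omega).
\end{equation}
We also note that Jensen's inequality gives
\begin{equation}\label{jensen}
L_i(u)\ge\int_M\log h_i\qquad\mbox{for all }u\in X .
\end{equation}

A sequence $u^k\in X$ is called \emph{almost critical} if $\|J'(u^k)\|_*\to0$. We write $f_i^k=f_i(u^k)$ and $L_i^k=L_i(u^k)$. By definition $u^k=v^k+\phi^k$ with $v^k,\phi^k\in X$ and
\begin{equation}\label{approx}
-\Delta_gv^k=\sum_{i\in I}(f_i^k-\rho_i)\av_i+\zeta^k,\qquad\|\phi^k\|+\|\zeta^k\|_{L^1}\to0 .
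\end{equation}
Since $\int_Mf_i^k=\rho_i$, the functions $\Delta_gv^k$ are bounded in $L^1$. Hence $v^k$ is bounded in $W^{1,q}$ for $q<2$. We pass to subsequences without changing notation. In particular we assume $f_i^k\,dV_g\rightharpoonup\nu_i$ as measures. The \emph{local mass} at $p\in M$ is
$$\sigma(p)=\frac1{4\pi}\sum_{i\in I}\nu_i(\{p\})\,\av_i ,$$
and $Z$ denotes the set of points where $\sigma(p)\neq0$.

\begin{lem}\label{conc}
Let $x\notin Z$ and $q<\infty$. Then each $e^{u_i^k}$ is bounded in $L^q$ on a neighborhood of $x$. If $L_i^k\to\infty$ for some $i$, then for this $i$
\begin{equation}\label{sum}
\rho_i=4\pi\sum_{p\in Z}\omega_i(\sigma(p)).
\end{equation}
\end{lem}

\noindent{\bf Proof of Lemma \ref{conc}:}
On a small coordinate disk $B$ around $x$, the quantity $\limsup_k\int_B|\Delta_gv^k|$ is as small as we wish. Write $v_i^k$ on $B$ as the sum of a function vanishing on $\partial B$ and a harmonic function. The harmonic part is bounded in $L^1(B)$, hence locally bounded. By \eqref{bmi}, $e^{v_i^k}$ is bounded in $L^{2q}$ near $x$. By the Moser--Trudinger inequality, $e^{\phi_i^k}$ is bounded in $L^{2q}(M)$. This proves the first statement.

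Taking $q$ large, we see that the integral of $f_i^k$ over a neighborhood of $x$ is $O(e^{-L_i^k})$. So if $L_i^k\to\infty$, the measure $\nu_i$ is carried by $Z$, which gives \eqref{sum}. $\Box$

\section{Holonomy and related estimates on the local mass}

In this section and the next, $u^k$ is almost critical and \emph{we assume that $v^k$ and $\phi^k$ are smooth}. This is no restriction. Apply the heat semigroup to both for a sufficiently short time. This changes them arbitrarily little in $X$, and it changes $\Delta_gv^k$ and $f_i^k$ arbitrarily little in $L^1$. So \eqref{approx} still holds with a new $\zeta^k$. The measures $\nu_i$ are unchanged, and $L_i^k$ and the Dirichlet integrals change by $o(1)$.

Fix $p\in M$ and an isothermal coordinate $z$ centered at $p$. We take it to be defined near the closed unit disk $\bar B_1$, and we assume that $\bar B_1\setminus\{0\}$ contains no point of $S$. The symbols $\Delta$, $dx$ and $ds$ refer to the Euclidean metric, and a bar over a function denotes its average on $\partial B_r$. Write $\mu=\mu_p$, and define $\gamma\in\fa$ by $\alpha_i(\gamma)=\gamma_{p,i}$. Each simple reflection moves $\mu-\gamma$ by a simple coroot, so
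\begin{equation}\label{shift}
w(\mu-\gamma)\in\mu-\gamma+Q\qquad\mbox{for all }w\in W .
\end{equation}

We have $\tilde h_i\,dV_g=\kappa_i(z)|z|^{2\gamma_{p,i}}dx$ with $\kappa_i$ positive and continuous. Put
$$U_i^k=u_i^k+2\gamma_{p,i}\log|z|+\log\big(\rho_i\kappa_i(0)\big)-L_i^k,\qquad E^k=\Delta v^k+\sum_{i\in I}e^{U_i^k}\av_i .$$
Then $f_i^k\,dV_g=(\kappa_i/\kappa_i(0))\,e^{U_i^k}dx$. By \eqref{approx} and the continuity of $\kappa_i$,
\begin{equation}\label{small}
\int_{B_1}e^{U_i^k}dx\le C,\qquad\int_{B_{r_k}}|E^k|\,dx\to0\quad\mbox{whenever }r_k\to0 .
\end{equation}
For $0<r\le1$ set
$$\sigma^k(r)=-\frac1{4\pi}\int_{B_r}\Delta v^k\,dx,\qquad\beta^k(r)=\sum_{i\in I}\int_{\partial B_r}e^{U_i^k/2}\,ds .$$
The functions $\sigma^k$ are uniformly bounded. The following notion takes the place of fast decay in \cite{lwz}.

\begin{Def}
A sequence of radii $r_k\to0$ is \emph{admissible with mass $\sigma$} if $\beta^k(r_k)\to0$ and $\sigma^k(r_k)\to\sigma$.
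\end{Def}

\begin{lem}\label{radii}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item If $b_k\to0$ and $b_k/a_k\to\infty$, there are admissible radii in $[a_k,b_k]$.
\item Given $a_k\to0$, there are admissible radii $r_k\ge a_k$ with mass $\sigma(p)$.
\item Given $b_k>0$, there are admissible radii $r_k<b_k$ with mass $0$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof of Lemma \ref{radii}:}
The Cauchy--Schwarz inequality and \eqref{small} give $\int_0^1\beta^k(r)^2\,dr/r\le C$, which implies (1).

If $b_k\to0$ slowly enough, then $b_k^2\ge a_k$, and the integrals of $f_i^k$ over $B_{b_k}$ and over $B_{b_k^2}$ both tend to $\nu_i(\{p\})$. By \eqref{approx}, $\sigma^k\to\sigma(p)$ uniformly on $[b_k^2,b_k]$. So (2) follows from (1).

For fixed $k$, both $\sigma^k(r)$ and $\beta^k(r)$ tend to $0$ as $r\to0$, because $\gamma_{p,i}>-1$. This gives (3). $\Box$

\medskip

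For $T\subset I$ let $W_T$ be the subgroup of $W$ generated by the reflections in $\alpha_i$, $i\in T$.

\begin{prop}\label{hol}
Let $r_k'<r_k$ be admissible radii with masses $\sigma'$ and $\sigma$, respectively. Let $T\subset I$ and suppose that
\begin{equation}\label{inactive}
\int_{B_{r_k}\setminus B_{r_k'}}\frac{e^{U_i^k/2}}{|z|}\,dx\to0\qquad\mbox{for all }i\notin T .
\end{equation}
Then $\mu-\sigma\in W_T(\mu-\sigma')+Q$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{hol}:}
Let $e_i^\pm$ be Chevalley generators of $\mathfrak g$, so that
$$[e_i^+,e_j^-]=\delta_{ij}\av_i,\qquad[\xi,e_i^\pm]=\pm\alpha_i(\xi)e_i^\pm\quad(\xi\in\fa).$$
The elements of $\im\fa$, together with $e_i^+-e_i^-$ and $\im(e_i^++e_i^-)$, generate the compact real form $\mathfrak k$. Let $\mathcal K$ be the corresponding compact simply connected group, with a bi-invariant metric. Let $\mathcal K_T$ be the connected subgroup obtained by using only the indices $i\in T$, together with all of $\im\fa$. It is closed, it contains the maximal torus $\exp(\im\fa)$, and its Weyl group is $W_T$.

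We need two standard facts, see \cite{btd}. Two elements of the maximal torus that are conjugate in $\mathcal K_T$ are conjugate under $W_T$. Also, for $\xi\in\fa$, we have $\exp(2\pi\im\xi)=1$ if and only if $\xi\in Q$.

\medskip

{\bf Step one: the connection.} We omit the index $k$ in this step. On $B_1\setminus\{0\}$ put $\Theta=v+2\gamma\log|z|$ and $b_i=\frac12e^{U_i/2}$, and define the smooth $\mathfrak k$-valued form
$$\mathcal A=\frac12\big(\Theta_z\,dz-\Theta_{\bar z}\,d\bar z\big)+\sum_{i\in I}b_i\big(e_i^+\,dz-e_i^-\,d\bar z\big).$$
Note that $\Theta$ is built from $v$, while $b_i$ is built from $u=v+\phi$. The curvature is $F\,dz\wedge d\bar z$, where $F=\partial_z\mathcal A_{\bar z}-\partial_{\bar z}\mathcal A_z+[\mathcal A_z,\mathcal A_{\bar z}]$. We have
\begin{align*}
\partial_z\mathcal A_{\bar z}-\partial_{\bar z}\mathcal A_z&=-\Theta_{z\bar z}-\sum_i\big((b_i)_z\,e_i^-+(b_i)_{\bar z}\,e_i^+\big),\\
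[\mathcal A_z,\mathcal A_{\bar z}]&=\frac12\sum_ib_i\big(\alpha_i(\Theta_z)e_i^-+\alpha_i(\Theta_{\bar z})e_i^+\big)-\sum_ib_i^2\av_i .
\end{align*}
Since $db_i=\frac12b_i\,\alpha_i(d\Theta+d\phi)$, it follows that
$$F=-\frac14E-\frac12\sum_ib_i\big(\alpha_i(\phi_z)e_i^-+\alpha_i(\phi_{\bar z})e_i^+\big).$$
By \eqref{small} and the conformal invariance of the Dirichlet integral,
\begin{equation}\label{curv}
\int_{B_{r_k}}|F|\,dx\le C\int_{B_{r_k}}|E|\,dx+C\|\phi\|\sum_i\Big(\int_{B_1}e^{U_i}dx\Big)^{1/2}\longrightarrow0 .
\end{equation}

\medskip

{\bf Step two: transport along circles and rays.} The transport $P_{\mathcal A}\in\mathcal K$ along a path $c$ is defined by $\dot P=P\mathcal A(\dot c)$, $P(0)=1$. For two forms $\mathcal A$ and $\mathcal B$, the curve $P_{\mathcal A}P_{\mathcal B}^{-1}$ has speed $|(\mathcal A-\mathcal B)(\dot c)|$, by bi-invariance. Hence
\begin{equation}\label{compare}
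\mathrm{dist}(P_{\mathcal A},P_{\mathcal B})\le\int_c|\mathcal A-\mathcal B| .
\end{equation}
Let $P_k(r,\theta)$ be the transport once around $\partial B_r$, starting at the angle $\theta$. On this circle the first term of $\mathcal A$ is $\frac12\im r\,\partial_r\Theta\,d\theta$. It takes values in an abelian algebra, and its integral is $2\pi\im(\gamma-\sigma^k(r))$. So \eqref{compare} gives
\begin{equation}\label{circle}
\mathrm{dist}\Big(P_k(r,\theta),\ \exp\big(2\pi\im(\gamma-\sigma^k(r))\big)\Big)\le C\beta^k(r).
\end{equation}

Let $\Pi_k(r,\theta)$ be the transport along the ray of angle $\theta$ from radius $r_k'$ to radius $r$. The gauge transform
$$\mathcal B=\Pi_k\mathcal A\Pi_k^{-1}-d\Pi_k\,\Pi_k^{-1}$$
has no radial component, and it agrees with $\mathcal A$ along $\partial B_{r_k'}$. Its curvature is conjugate to that of $\mathcal A$, so $|\partial_r\mathcal B_\theta|\le Cr|F|$. Apply \eqref{compare} to the forms $\mathcal B_\theta(r_k,\cdot)\,d\theta$ and $\mathcal B_\theta(r_k',\cdot)\,d\theta$. For every $\theta$ we get
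\begin{equation}\label{stokes}
\mathrm{dist}\Big(\Pi_k(r_k,\theta)\,P_k(r_k,\theta)\,\Pi_k(r_k,\theta)^{-1},\ P_k(r_k',\theta)\Big)\le C\int_{B_{r_k}}|F|\,dx .
\end{equation}

\medskip

{\bf Step three: choice of a ray.} By \eqref{inactive} and Fubini's theorem, there are angles $\theta_k$ along whose rays
$$\sum_{i\notin T}\int_{r_k'}^{r_k}e^{U_i^k/2}\,dr\to0 .$$
If the terms with $i\notin T$ are deleted from $\mathcal A$, the transport lies in $\mathcal K_T$. So by \eqref{compare}, a subsequence of $\Pi_k(r_k,\theta_k)$ converges to an element of $\mathcal K_T$.

Now \eqref{curv}, \eqref{circle} and \eqref{stokes} show that $\exp(2\pi\im(\gamma-\sigma))$ and $\exp(2\pi\im(\gamma-\sigma'))$ are conjugate in $\mathcal K_T$. Therefore $\gamma-\sigma\in W_T(\gamma-\sigma')+Q$. By \eqref{shift} we may replace $\gamma$ by $\mu$. Proposition \ref{hol} is proved. $\Box$

\begin{prop}\label{quant}
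For every almost critical sequence and every $p\in M$,
$$\sigma(p)\in\mu_p-W\mu_p+Q .$$
In particular $\sigma(p)\in Q$ for $p\notin S$, and $Z$ is finite.
\end{prop}

\noindent{\bf Proof of Proposition \ref{quant}:}
Apply Proposition \ref{hol} with $T=I$ to the radii given by parts (2) and (3) of Lemma \ref{radii}. For $p\notin S$ use \eqref{shift} with $\gamma=0$. Each point of $Z\setminus S$ then carries mass at least $4\pi$, so $Z$ is finite. $\Box$

\section{A lower bound for the energy near a singular source}

We keep the notation of section three. Put $\Lambda_k=\max_iL_i^k$ and assume that
\begin{equation}\label{hyp}
\Lambda_k\to\infty,\qquad\|u^k\|^2\le C\Lambda_k,\qquad L_i^k/\Lambda_k\to\ell_i\quad(i\in I).
\end{equation}
By \eqref{jensen}, $0\le\ell_i\le1$. Define $\ell\in\fa$ by $\alpha_i(\ell)=\ell_i$.

\begin{prop}\label{energy}
Under \eqref{hyp} there is $w\in W$ such that $\sigma(p)\in\mu-w\mu+Q$ and, along a subsequence,
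\begin{equation}\label{lower}
\liminf_{k\to\infty}\frac1{2\Lambda_k}\int_{B_1}|\nabla u^k|^2\,dx\ \ge\ 4\pi\langle\ell,\mu-w\mu\rangle .
\end{equation}
\end{prop}

The point is that the same $w$ appears in both statements. For $s\ge0$ put
$$V^k(s)=\Lambda_k^{-1}\,\bar u^k(e^{-\Lambda_ks})-2s\mu-\ell .$$
The definition of $U_i^k$ gives, uniformly in $s$,
\begin{equation}\label{UV}
\bar U_i^k(r)+2\log r=\Lambda_k\big(\alpha_i(V^k(s))+o(1)\big),\qquad r=e^{-\Lambda_ks}.
\end{equation}
Keeping only the circular average in the Dirichlet integral, we find
\begin{equation}\label{dir}
\pi\int_0^\infty|(V^k)'+2\mu|^2\,ds\le\frac1{2\Lambda_k}\int_{B_1}|\nabla u^k|^2\,dx\le C .
\end{equation}
By the trace inequality $|\bar u^k(1)|\le C\|u^k\|=o(\Lambda_k)$. Therefore, uniformly in $s$,
\begin{equation}\label{tail}
|V^k(s)+2s\mu+\ell|\le C\sqrt s+o(1).
\end{equation}
A subsequence of $V^k$ converges locally uniformly, and weakly in $H^1_{loc}[0,\infty)$, to a path $V$ with $V(0)=-\ell$.

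\begin{lem}\label{path}
We have $\alpha_i(V(s))\le0$ for all $i$ and $s$. If $\alpha_i(V)<0$ on a closed interval with endpoints $0\le a<b\le\infty$, then
$$\int_{\{e^{-\Lambda_kb}<|z|<e^{-\Lambda_ka}\}}\frac{e^{U_i^k/2}}{|z|}\,dx\to0 .$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{path}:}
By Jensen's inequality on circles and \eqref{small},
$$\int_0^1e^{\bar U_i^k(r)+2\log r}\,\frac{dr}r\le C .$$
In view of \eqref{UV}, $\alpha_i(V)$ cannot be positive on an interval. This is the first statement.

For the second, recall that $\alpha_i(\mu)>0$. By \eqref{UV} and \eqref{tail} there is $c>0$ such that, for large $k$,
$$\bar U_i^k(r)+2\log r\le-2c\Lambda_k(1+s)\qquad\mbox{for }s\mbox{ between $a$ and $b$}.$$
Consider the measure $d\lambda=|z|^{-2}dx=\Lambda_k\,ds\,d\theta$, and let $D_k\subset B_1$ be the set where $u_i^k-\bar u_i^k>c\Lambda_k$. The Poincar\'e inequality on circles and \eqref{hyp} give
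$$\lambda(D_k)\le\frac1{(c\Lambda_k)^2}\int_{B_1}|u_i^k-\bar u_i^k|^2\,d\lambda\le\frac{C\|u^k\|^2}{\Lambda_k^2}\le\frac C{\Lambda_k}.$$
Hence
$$\int_{D_k}\frac{e^{U_i^k/2}}{|z|}\,dx\le\Big(\int_{B_1}e^{U_i^k}dx\Big)^{1/2}\lambda(D_k)^{1/2}\to0 .$$
On the rest of the region we have $|z|e^{U_i^k/2}\le e^{-c\Lambda_k(1+s)/2}$. The integral of this bound against $d\lambda$ tends to $0$. $\Box$

\medskip

\noindent{\bf Proof of Proposition \ref{energy}:}
Let $T(s)=\{i:\alpha_i(V(s))=0\}$. By \eqref{tail}, $T(s)$ is empty for large $s$. By continuity, $T(s')\subset T(s)$ for all $s'$ near $s$. By compactness (Cousin's lemma) there are numbers
$$0=\tau_0<\tau_1<\dots<\tau_m<\tau_{m+1}=\infty$$
and finite $s_j\in[\tau_j,\tau_{j+1}]$, $0\le j\le m$, such that
\begin{equation}\label{tags}
T(s)\subset T(s_j)\qquad\mbox{for all $s$ between $\tau_j$ and $\tau_{j+1}$, endpoints included}.
\end{equation}

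By Lemma \ref{radii} we can choose admissible radii $r_{0,k}>r_{1,k}>\dots>r_{m+1,k}$, with masses $\sigma_0,\dots,\sigma_{m+1}$, such that $\sigma_0=\sigma(p)$, $\sigma_{m+1}=0$ and
$$\Lambda_k\tau_j\le\log(1/r_{j,k})\le\Lambda_k\tau_j+\sqrt{\Lambda_k}\qquad(0\le j\le m).$$
If $i\notin T(s_j)$, then by \eqref{tags} $\alpha_i(V)$ is negative between $\tau_j$ and $\tau_{j+1}$, and also slightly beyond $\tau_{j+1}$ when $j<m$. So Lemma \ref{path} verifies \eqref{inactive} between the radii $r_{j+1,k}$ and $r_{j,k}$, with $T=T(s_j)$. Proposition \ref{hol} yields $y_j\in W_{T(s_j)}$ such that
$$\mu-\sigma_j\in y_j(\mu-\sigma_{j+1})+Q,\qquad0\le j\le m .$$
Put $w_{m+1}=1$, $w_j=y_jw_{j+1}$ and $\eta_j=\mu-w_j\mu$. By downward induction $\sigma_j\in\eta_j+Q$. Thus $w=w_0$ satisfies the first assertion.

The difference $\eta_j-\eta_{j+1}=w_{j+1}\mu-y_jw_{j+1}\mu$ is a linear combination of the $\av_i$ with $i\in T(s_j)$. By the definition of $T(s_j)$,
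\begin{equation}\label{orth}
\langle V(s_j),\eta_j-\eta_{j+1}\rangle=0 .
\end{equation}
Since $|w_j\mu|=|\mu|$, we also have the identity
\begin{equation}\label{square}
|V'+2\mu|^2=4\langle V',\eta_j\rangle+|V'+2w_j\mu|^2 .
\end{equation}
Set $s_{-1}=0$ and use \eqref{square} on $[s_{j-1},s_j]$. Summing by parts, and using \eqref{orth} and $\eta_{m+1}=0$, we obtain
\begin{align*}
\frac14\int_0^{s_m}|V'+2\mu|^2\,ds&\ge\sum_{j=0}^m\langle V(s_j)-V(s_{j-1}),\eta_j\rangle\\
&=-\langle V(0),\eta_0\rangle+\sum_{j=0}^m\langle V(s_j),\eta_j-\eta_{j+1}\rangle=\langle\ell,\mu-w\mu\rangle .
\end{align*}
Together with \eqref{dir} and weak lower semicontinuity, this gives \eqref{lower}. Proposition \ref{energy} is proved. $\Box$

\section{Compactness}

\noindent{\bf Proof of Theorem \ref{main}:}
If \eqref{alt} fails for all $\epsilon$ and $R$, there is an almost critical sequence with $\|u^k\|\to\infty$ and $J(u^k)\le o(1)\|u^k\|^2$. As explained in section three, we may take $v^k$ and $\phi^k$ smooth. We have
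$$\Big(\frac12-o(1)\Big)\|u^k\|^2\le\sum_{i\in I}d_i\rho_iL_i^k .$$
So \eqref{hyp} holds along a subsequence, $\max_i\ell_i=1$, and
\begin{equation}\label{upper}
\limsup_{k\to\infty}\frac{\|u^k\|^2}{2\Lambda_k}\le\sum_{i\in I}d_i\rho_i\ell_i .
\end{equation}
Apply Proposition \ref{energy} successively in disjoint coordinate disks around the points of $S$. This produces elements $w_p\in W$. Put
$$N_i=\frac{\rho_i}{4\pi}-\sum_{p\in S}\omega_i(\mu_p-w_p\mu_p).$$
Note that $\langle\ell,\xi\rangle=\sum_id_i\ell_i\,\omega_i(\xi)$ for $\xi\in\fa$. Adding the inequalities \eqref{lower} and comparing with \eqref{upper}, we get
$$\sum_{i\in I}d_i\ell_iN_i\ge0 .$$
Hence there is an index $i$ with $\ell_i>0$ and $N_i\ge0$.

For this index $L_i^k\to\infty$, so \eqref{sum} holds. By Proposition \ref{quant}, $\omega_i(\sigma(p))$ is an integer for $p\notin S$. By Proposition \ref{energy}, it differs from $\omega_i(\mu_p-w_p\mu_p)$ by an integer for $p\in S$. So $N_i$ is a nonnegative integer. This means $\rho_i\in\Gamma_i$, a contradiction, and \eqref{alt} is proved.

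Now let $\sup_kJ(u^k)<\infty$ and $J'(u^k)\to0$ in $X^*$. By \eqref{alt} the sequence is bounded, so we may assume that it converges weakly. By \eqref{cc},
$$-\Delta_gu^k=J'(u^k)+\sum_i(f_i^k-\rho_i)\av_i$$
converges in $X^*$. Thus $u^k$ converges in $X$, and the limit is a solution. Theorem \ref{main} is proved. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{reg}:}
Now \eqref{approx} holds with $\zeta^k=0$. If some $L_i^k$ were unbounded, then \eqref{jensen}, \eqref{sum} and Proposition \ref{quant} would give $\rho_i\in4\pi\mathbb N$. So we may assume that $L_i^k\to L_i\in\mathbb R$, that $v^k\to v$ in $L^1$ and almost everywhere, and that $\phi^k\to0$ almost everywhere. By Lemma \ref{conc}, $\nu_i$ is the sum of its finitely many atoms and the integrable density $f_i=\rho_ih_ie^{v_i-L_i}$. Moreover $-\Delta_gv=\sum_i(\nu_i-\rho_i)\av_i$.

We show that $Z=\emptyset$ by an integrability argument of the type used in \cite{bma}. Suppose $p\in Z$ and write $\sigma=\sigma(p)\in Q$. The numbers $\alpha_i(\sigma)$ are integers, $\omega_i(\sigma)\ge0$, and
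$$0<|\sigma|^2=\sum_id_i\,\omega_i(\sigma)\,\alpha_i(\sigma).$$
So the set $T=\{i:\alpha_i(\sigma)\ge1\}$ is not empty. Near $p$ we have
$$v_j=2\alpha_j(\sigma)\log\frac1{|z|}+\tilde v_j,\qquad-\Delta_g\tilde v_j=\sum_{l\in I}a_{jl}(f_l-\rho_l).$$
For $j\notin T$ we have $\alpha_j(\sigma)\le0$. Then \eqref{bmi}, applied on a small disk, gives $f_j\in L^2$ near $p$.

Choose $c_i>0$ for $i\in T$, with sum $1$, such that $\sum_{i\in T}c_ia_{ij}\ge0$ for all $j\in T$. For instance, take $\sum c_i\alpha_i$ proportional to the sum of the positive roots generated by $T$. Then $-\Delta_g\sum_{i\in T}c_i\tilde v_i$ is bounded below by an $L^2$ function near $p$. So $\sum_{i\in T}c_i\tilde v_i$ is bounded below near $p$, and by convexity
$$\sum_{i\in T}c_ie^{v_i}\ge\exp\Big(\sum_{i\in T}c_iv_i\Big)\ge c|z|^{-2}.$$
This contradicts $f_i\in L^1$.

Hence $Z=\emptyset$, and the $f_i^k$ are bounded in $L^2(M)$ by Lemma \ref{conc}. So $v^k$ is bounded in $H^2$, and $u^k=v^k+\phi^k$ has a convergent subsequence in $X$. $\Box$

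\medskip

\noindent{\bf Proof of Corollary \ref{morse}:}
We use the deformation theorem \cite{chang}. It says that if a $C^1$ functional satisfies the Palais--Smale condition and has no critical value in $[a,b]$, where $b\le\infty$, then $\{J\le a\}$ is a deformation retract of $\{J\le b\}$.

By \eqref{alt}, the critical points with $J\le0$ form a bounded set. So the critical values are bounded below, and all inclusions between sufficiently low sublevels are homotopy equivalences. If $\hat J$ corresponds to other potentials, then $|J-\hat J|\le C$, and
$$\{J\le a-2C\}\subset\{\hat J\le a-C\}\subset\{J\le a\}\subset\{\hat J\le a+C\}.$$
For very negative $a$, the composition of any two consecutive inclusions is a homotopy equivalence. Hence so is the middle inclusion. Finally, if there is no solution, then $\{J\le a\}$ is a deformation retract of $X$ and is contractible. $\Box$

\medskip

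\noindent{\bf Proof of Corollary \ref{flow}:}
The integrals $\int_Me^{u_i}$ are constant in time, and
$$\frac d{dt}J(\hat u)=-\sum_id_i\int_Me^{u_i}(\partial_tu_i)^2 .$$
If $J(\hat u(t))$ is bounded below, the right side tends to $0$ along some $t_k\to\infty$. By the equation and the Cauchy--Schwarz inequality, $J'(\hat u(t_k))\to0$ in $L^1$. By \eqref{alt}, $\hat u(t_k)$ is bounded in $X$. By \eqref{cc}, any weak limit is a solution. $\Box$

\section{Construction of noncompact sequences}

In this section the $h_i$ are smooth and $\Lambda\to\infty$ is a parameter. We call a quantity \emph{negligible} if it is $O(e^{-c\Lambda})$ for some $c>0$. We use the following remark. Suppose that $\|\mathcal E\|_{L^1}$ is negligible and that $\|\mathcal E\|_{L^q}\le e^{C\Lambda}$ for some $q>1$. By interpolation $\mathcal E\to0$ in $L^{q'}$ for $q'>1$ close to $1$, and hence in $H^{-1}$. The $L^q$ bound will be evident in both constructions, so only the $L^1$ norm needs to be estimated.

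\medskip

\noindent{\bf Proof of Theorem \ref{sharp}(1):}
Write $t$ as in Definition \ref{def1}. At a point $p\notin S$, the reflection $w$ in $\alpha_j$ gives $\mu_p-w\mu_p=\av_j$. Add to $S$ a set of $N$ such points with $j=i$, and one such point for each $j\ne i$. We obtain a finite set $P\supset S$ and elements $w_p\in W$, $p\in P$. Define $\rho$ by
$$\sum_{j\in I}\rho_j\av_j=4\pi\sum_{p\in P}\eta_p,\qquad\eta_p=\mu_p-w_p\mu_p .$$
Then $\rho_i=t$ and all $\rho_j$ are positive. We place a tower of Liouville bubbles at each point of $P$. Towers of exact solutions appear in \cite{mpw}, and radial families with masses $\eta_p$ in \cite{nie2}.

\medskip

{\bf Step one: the scales.} Fix $\ell\in\fa$ with all $\ell_j=\alpha_j(\ell)>0$, such that each of the half lines
$$s\mapsto-\ell-2s\,w_p\mu_p,\qquad s\ge0,$$
meets the root hyperplanes one at a time. This holds for generic $\ell$. Let $V_p(s)$ be the $W$-conjugate of this point on which all $\alpha_j$ are nonpositive.

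The path $V_p$ is piecewise linear, with corners $0<s_1<\dots<s_m$, where we suppress the dependence on $p$. At $s_l$ exactly one simple root $\alpha_{j_l}$ vanishes on $V_p$. At all other times $\alpha_j(V_p)<0$ for every $j$. Put $s_0=0$ and $s_{m+1}=\infty$. On $(s_l,s_{l+1})$ we have $V_p'=-2\mu^{(l)}$, where $\mu^{(l)}\in W\mu_p$ and
$$\mu^{(0)}=w_p\mu_p,\qquad\mu^{(l)}=\mu^{(l-1)}+m_l\av_{j_l},\qquad m_l=\alpha_{j_l}(\mu^{(l)})>0 .$$
The last direction $\mu^{(m)}$ is dominant, so it equals $\mu_p$. Thus $\sum_lm_l\av_{j_l}=\eta_p$. Put $\delta_l=c_le^{-\Lambda s_l}$, with constants $c_l>0$ to be chosen.

\medskip

{\bf Step two: the approximate solution.} Take disjoint coordinate disks around the points of $P$, and cutoff functions $\chi_p$ supported in them and equal to $1$ near $p$. Define
$$u=4\pi\sum_{p\in P}G(\cdot,p)\,\eta_p-\sum_{p\in P}\chi_p\sum_l\log\Big(1+\frac{\delta_l^{2m_l}}{|z|^{2m_l}}\Big)\av_{j_l}+\mathrm{const},$$
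where the constant makes $u\in X$. This constant is negligible. Near $p$, apart from this constant, $u$ is the sum of a fixed smooth function and
$$\Psi_p=-\sum_l\log\big(\delta_l^{2m_l}+|z|^{2m_l}\big)\av_{j_l}.$$
Up to an error that is negligible in $L^\infty$,
\begin{equation}\label{tower}
-\Delta_gu=\sum_{p,l}\chi_pb_l\,\av_{j_l}-\sum_j\rho_j\av_j,\qquad b_l\,dV_g=\frac{4m_l^2\delta_l^{2m_l}|z|^{2m_l-2}}{(\delta_l^{2m_l}+|z|^{2m_l})^2}\,dx .
\end{equation}
Each $b_l$ has mass $4\pi m_l$, up to a negligible error.

Let $\hat f_j=\tilde h_je^{u_j-\Lambda\ell_j}$. It is negligible away from $P$. Near $p$ we have, up to a negligible relative error,
$$\hat f_j\,dV_g=a_j(z)\,|z|^{2\alpha_j(\mu_p)}e^{\alpha_j(\Psi_p)-\Lambda\ell_j}\,\frac{dx}{|z|^2},$$
where $a_j$ is smooth, positive and independent of $\Lambda$. At $|z|=e^{-\Lambda s}$, the logarithm of the coefficient of $dx/|z|^2$ equals $\Lambda\alpha_j(V_p(s))+O(1)$.

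Fix a small $\epsilon>0$. Then $\hat f_j$ has negligible mass outside the annuli $\{|s-s_l|\le\epsilon\}$ with $j_l=j$, and $b_l$ has negligible mass outside the $l$-th annulus. In the $l$-th annulus, $|z|/\delta_{l'}$ is negligible for $l'<l$, and $\delta_{l'}/|z|$ is negligible for $l'>l$. So there, with $j=j_l$ and up to a negligible relative error,
$$\hat f_j\,dV_g=\frac{C_l\,|z|^{2m_l-2}}{(\delta_l^{2m_l}+|z|^{2m_l})^2}\,dx,\qquad C_l=a_j(0)\,e^{-\Lambda\ell_j}\prod_{l'<l}\delta_{l'}^{-2m_{l'}a_{jj_{l'}}} .$$
Since $\alpha_j(V_p(s_l))=0$, the ratio $C_l/\delta_l^{2m_l}$ does not depend on $\Lambda$. It is $c_l^{-2m_l}$ times a positive function of $c_1,\dots,c_{l-1}$. We choose $c_1,c_2,\dots$ successively so that this ratio equals $4m_l^2$.

With this choice, $\hat f_j-\sum_{p,\,l:\,j_l=j}\chi_pb_l$ is negligible in $L^1$. In particular $\int_M\hat f_j-\rho_j$ is negligible. So $L_j(u)=\Lambda\ell_j+O(1)$, and $f_j(u)-\hat f_j$ is negligible in $L^1$. By \eqref{tower} and the remark at the start of this section, $J'(u)\to0$ in $X^*$.

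\medskip

{\bf Step three: the energy.} The function $r\Psi_p'(r)$ differs from the step function $-(V_p'(s)+2\mu_p)$ by a term that is bounded in $L^\infty$ and in $L^1(dr/r)$. Also $\nabla\Psi_p$ is bounded in $L^1(dx)$. Therefore
$$\frac12\|u\|^2=\pi\Lambda\sum_{p\in P}\int_0^\infty|V_p'+2\mu_p|^2\,ds+O(1).$$
On $(s_l,s_{l+1})$, the identity \eqref{square} gives $|V_p'+2\mu_p|^2=4\langle V_p',\mu_p-\mu^{(l)}\rangle$. Since $V_p(s_l)$ is orthogonal to $\av_{j_l}$, summation by parts shows that the integral equals $4\langle\ell,\eta_p\rangle$. Hence
$$\frac12\|u\|^2=4\pi\Lambda\sum_{p\in P}\langle\ell,\eta_p\rangle+O(1)=\sum_jd_j\rho_jL_j(u)+O(1).$$
So $J(u)$ is bounded while $\|u\|\to\infty$, and the Palais--Smale condition fails. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{sharp}(2):}
We write $u$, $\tilde h$, $\rho$ for $u_1$, $\tilde h_1$, $\rho_1$. Put $\rho^0=\rho-4\pi$, so that $0<\rho^0<4\pi\min\{1,\gamma-1\}$. In this range the functional for the source strength $\gamma-2>-1$ is coercive, by Troyanov's inequality \cite{tr}. Its minimizer $u^0$ is H\"older continuous, and for some constant $c^0$ it satisfies
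$$-\Delta_gu^0=2(f^0-\rho^0),\qquad f^0=\tilde h\,e^{8\pi G(\cdot,p)+u^0-c^0},\qquad\int_Mf^0=\rho^0 .$$
Let $q$ be the point with coordinate $z=\xi:=e^{-\Lambda}$, and let $\chi$ be a cutoff function equal to $1$ near $p$. Put
$$u=u^0+8\pi G(\cdot,q)-2\chi\log\Big(1+\frac{\delta^2}{|z-\xi|^2}\Big),\qquad b\,dV_g=\frac{4\delta^2\,dx}{(\delta^2+|z-\xi|^2)^2}.$$
Then $-\Delta_gu=2(f^0+\chi b-\rho)+O(\delta^2)$. Let $\hat f=\tilde he^{u-c^0}$. Near $p$,
$$\hat f\,dV_g=\frac{a_\xi(z)\,|z|^{2\gamma}}{(\delta^2+|z-\xi|^2)^2}\,dx ,$$
where $a_\xi$ does not depend on $\delta$, and is positive and H\"older continuous uniformly in $\xi$. Define $\delta$ by $4\delta^2=a_\xi(\xi)\,\xi^{2\gamma}$, and fix $0<\epsilon<\gamma-1$.

In the disk $\{|z-\xi|\le\xi^{1+\epsilon}\}$, the ratio $\hat f/b$ differs from $1$ by a negligible amount. This disk carries all but a negligible part of the mass of $b$. Outside $\{|z|\le\xi^{1/2}\}$, the ratio $\hat f/f^0$ differs from $1$ by a negligible amount. That region carries all but a negligible part of the mass of $f^0$. In the remaining region, the mass of $\hat f$ is $O(\xi^{2\gamma-2-2\epsilon}+\xi^{\gamma-1})$, which is negligible.

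So $\hat f-f^0-\chi b$ is negligible in $L^1$. After subtracting the mean of $u$, we conclude as before that $J'(u)\to0$ in $X^*$. The measures $f_1(u)\,dV_g$ converge to $f^0dV_g+4\pi\delta_p$. By \eqref{cc}, the sequence is therefore unbounded. Theorem \ref{sharp} is proved. $\Box$

\end{document}
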